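# Split-Recombination of Arbitrary Localized 2D Matter Waves by Trap Modulation at Constant Interaction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which states of a two-dimensional condensate can be prepared by modulating only a harmonic trap. The Gross-Pitaevskii (GP) equation has a fixed nonzero interaction strength and an arbitrary atom number, which may exceed the collapse threshold. We prove that, for smooth exponentially localized initial states at rest at the trap centre, parity is the only obstruction. An even or odd state can be steered arbitrarily close to every state of the same norm and parity. Any other state can be steered arbitrarily close to every state of the same norm. The transfer can be made in any prescribed time, and no collapse occurs. In particular, one smooth modulation can split a condensate into prescribed solitons and recombine them infinitely often. The proof uses four-wave mixing to cancel the accumulated nonlinear phase without reversing the sign of the interaction.

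## I. INTRODUCTION

An attractive Bose-Einstein condensate in two dimensions can collapse once its norm exceeds that of the Townes soliton. A standard remedy is to modulate the scattering length [1]. Splitting a bright soliton usually needs an additional tool as well, such as Feshbach tuning [2] or a barrier [3].

Ramesh Kumar, Wen, Radha and Liu [4] proposed using the trap instead. They found exact one- and two-soliton solutions in an isotropic time-dependent trap at constant attraction, including a pair that separates and overlaps again. These are line solitons of infinite norm, and the effect requires special initial data. For finite norm, simulations by Luo *et al.* [5] show that isotropic modulation raises the collapse threshold by about 1.5%. Haine *et al.* [6] observed numerically that the interaction lets trap feedback act on higher modes.

Rigorous global controllability is known for linear [7,8] and logarithmic [9] Schrödinger equations, and for polynomial nonlinearities on tori [10]. All these results use non-quadratic control potentials. As in Duca and Nersesyan [11], such potentials are typically used first to imprint arbitrary phases.

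Can the trap alone turn a given localized condensate into any other, and then undo the change? There are two difficulties. Quadratic potentials generate only a finite-dimensional group of linear motions, so every other change of shape must come from the interaction. Also, the interaction has a fixed sign, so its action cannot simply be run backwards. We overcome both and obtain all reachable states. To our knowledge, this is the first such classification for the GP equation with the harmonic trap as the only control.

## II. MODEL

We consider

$$i\partial_t\psi+\tfrac12\Delta\psi+g|\psi|^2\psi-\tfrac12\,x\cdot K(t)x\,\psi=0,\qquad x\in\mathbb R^2, \tag{1}$$

where $g\neq0$ is constant and $K(t)$ is a real symmetric matrix. The trap may be anisotropic and, as in [4], confining or expulsive. The model of [4] has $K=-2\Omega^2I$.

Write $p=-i\nabla$. For real symmetric $Q,A$, define lenses, flights and nonlinear phase shifts by

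$$L_Q=e^{ix\cdot Qx/2},\qquad F_A=e^{-ip\cdot Ap/2},\qquad N_su=e^{is|u|^2}u .$$

Lenses, flights and constant phases generate the metaplectic group $\mathcal G$. It contains the Fourier transform and the propagators of the linear part of (1) [12].

A Schwartz function $\psi$ is *localized* if $e^{a|x|}U\psi\in L^2$ for some $a>0$ and $U\in\mathcal G$. Examples are ground, excited and vortex states of the static trap, finite sums of Townes solitons, and all smooth compactly supported functions. The centre of mass decouples in (1), so we take the mean position and momentum to be zero.

Let $\mathbb S(\psi_0)$ be the set of $L^2$ functions with the same norm as $\psi_0$, restricted to even (odd) functions if $\psi_0$ is even (odd). Solutions cannot leave this set.

**Theorem.** *Let $\psi_0\ne0$ be localized, with zero mean position and momentum. Let $\psi_1\in\mathbb S(\psi_0)$ and $t_*,\epsilon>0$. There is a smooth $K$, equal to $I$ near $0$ and $t_*$, such that (1) has a Schwartz solution on $[0,t_*]$ with $\psi(0)=\psi_0$ and*

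$$\min_{\beta\in\mathbb R}\|\psi(t_*)-e^{i\beta}\psi_1\|_{L^2}<\epsilon .$$

We first identify the operations that the trap can perform. Let $\Sigma$ be the space of $u$ with $x^\alpha\partial^\beta u\in L^2$ for $|\alpha|+|\beta|\le2$. It is an algebra on which $\mathcal G$ acts by bounded operators. If $U(t)$ is the linear propagator, then $u=U(t)^{-1}\psi$ solves an ordinary differential equation in $\Sigma$:

$$\dot u=ig\,U(t)^{-1}\big(|U(t)u|^2U(t)u\big). \tag{2}$$

The usual product estimates preserve the Schwartz class as long as this solution exists.

**Lemma 1.** *Apply to $\psi_0$ a finite composition of elements of $\mathcal G$ and maps $N_s$ with $sg\geq0$. Up to a constant phase, the result is a limit in $\Sigma$ of states $\psi(t_*)$, with $K$ as in the Theorem.*

*Proof.* We use the scaling transformation [13,14] in fixed orthogonal axes. Choose $\theta_j(t)$ with $\dot\theta_j>0$ and put $r_j=\dot\theta_j^{-1/2}$. Require $\theta_j=0$, $r_j=1$ and $\dot r_j=0$ initially. For $K=\mathrm{diag}(r_j^{-4}-\ddot r_j/r_j)$,

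$$U(t)u=(r_1r_2)^{-1/2}e^{i\sum_j\dot r_jx_j^2/2r_j}\,(R_\theta u)(x_1/r_1,x_2/r_2), \tag{3}$$

where $R_\theta=\exp[-\frac i2\sum_j\theta_j(p_j^2+x_j^2)]$ is uniformly bounded on $\Sigma$. Equation (2) becomes

$$\dot u=ig\,(\dot\theta_1\dot\theta_2)^{1/2}R_\theta^{-1}\big(|R_\theta u|^2R_\theta u\big). \tag{4}$$

On any time interval, let $\theta_1$ make almost all of its increase in the first half and $\theta_2$ in the second. Then $\int(\dot\theta_1\dot\theta_2)^{1/2}dt$ can be made arbitrarily small, while the final values of $\theta_j>0$, $r_j$ and $\dot r_j$ are prescribed. By the Iwasawa decomposition of $SL_2(\mathbb R)$, (3) then approximates any lens or flight that is diagonal in these axes, uniformly on bounded sets. The axes are arbitrary, so we obtain all of $\mathcal G$.

Next let $\theta_1=\theta_2$ rise from $0$ to $h$, and remove the final $U(t)$ by the preceding construction. The resulting map is $u\mapsto u+igh|u|^2u+o(h)$, uniformly on compact sets, and has local Lipschitz constant $1+O(h)$. Its $n$th iterate with $h=s/gn$ converges to $N_s$.

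Each block can have any duration, so the total can be $t_*$. Finally, a change of $K$ that is small in $L^1$ makes it smooth and equal to $I$ near the endpoints. By strong continuity of the metaplectic action, this changes the solution of (2) arbitrarily little. ∎

Complex conjugation preserves $\mathcal G$ and exchanges $N_s$ with $N_{-s}$. We may therefore assume $g>0$.

Let $\mathcal R$ be the $L^2$ closure of the set of states obtained from $\psi_0$ by the compositions in Lemma 1. It is invariant under $\mathcal G$ and under $N_s$ for $s\geq0$, because these maps are continuous on $L^2$. It remains to prove that $\mathcal R=\mathbb S(\psi_0)$.

## III. PHASE IMPRINTING ON ONE CONDENSATE

**Proposition.** *Let $\psi\in\mathcal R$ be a Schwartz function with real-analytic density $\rho=|\psi|^2$. Assume either that* (A) *$\rho$ has no centre of symmetry, or that* (S) *$\psi$ is even or odd. Then $e^{if}\psi\in\mathcal R$ for every real trigonometric polynomial $f$, assumed even in case* (S).

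The proof lets the state acquire a large phase $\sigma\rho$. Four-wave mixing then creates weak ripples with chosen phases. We amplify them into a sawtooth that cancels the accumulated phase modulo $2\pi$ and leaves $f$.

### A. Resonant quartets

Set

$$D(x,y,z)=\rho(x+y+z)-\rho(x+y)-\rho(x+z)+\rho(x),$$

$$W=y\odot z=\tfrac12(yz^{\mathsf T}+zy^{\mathsf T}),\qquad B\cdot W=\operatorname{tr}BW=y\cdot Bz .$$

A *quartet* is a point $q=(x,y,z,B)$, with $y,z$ linearly independent and $B$ symmetric, such that

$$\nabla_yD=Bz,\qquad \nabla_zD=By. \tag{5}$$

Its *base* is $x$, its *wave vector* is $k=-\nabla_xD$, and its *label* is $(W,B,D)$. Its *copies* are itself and the quartets obtained by exchanging $y,z$ and, in case (S), by reversing the signs of $x,y,z$. We call $q$ *regular* if:

1. $B$ is invertible, $k\ne0$, and $\psi\neq0$ at $x$, $x+y$, $x+z$ and $x+y+z$.
2. The map $\Psi(x,y,z,B)=(\nabla_yD-Bz,\ \nabla_zD-By,\ W,\ B)$ is an immersion at $q$.
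3. Only copies of $q$ have its label, and no quartet has label $(-W,B,-D)$.

We use the following compactness property twice.

**(C)** If $W_n\to W\ne0$, $B_n$ tends to an invertible matrix, and the errors in (5) tend to zero, then $(x_n,y_n,z_n)$ is bounded.

Indeed, $\nabla\rho$ is bounded, so $y_n,z_n$ are bounded. If $|x_n|\to\infty$ along a subsequence, then (5) forces $y_n,z_n\to0$ there, contradicting $W\ne0$.

Let $\mathcal O$ be the open set of pairs $(x,k)$ near which there is a smooth family of regular quartets parametrized by base and wave vector.

**Lemma 2.** *For almost every $(x_0,k)$, we have $(x_0,\ell^2k)\in\mathcal O$ for all sufficiently small $\ell>0$.*

*Proof. Step 1: the base point.* Let $H=\nabla^2\rho$ and $T_x=\nabla^3\rho(x)=dH(x)$. For small $v$, the function $\rho-v\cdot x$ has a local maximum. Thus the image of $\nabla\rho$ has interior, and Sard's theorem gives $\det H\not\equiv0$.

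Also, $dH$ has rank two somewhere. Otherwise $T_x=c\,e\otimes e\otimes e\neq0$ on an open set, with $e=e(x)$ a unit vector. Locally the image of $H$ is a curve with tangent $e\otimes e$. Hence $e$ is constant along the level curves of $H$. These curves are perpendicular to $e$, so they are straight. Analyticity and decay along the full lines give $H=0$ on the open set, a contradiction.

By analyticity, the set $\mathcal Z$ where $\operatorname{rank}dH<2$ is null. Near a point outside $\mathcal Z$, choose a linear projection $\pi$ onto $\mathbb R^2$ for which $\pi H$ is a local diffeomorphism. The set $\pi H(\mathcal Z)$ is null. So, for almost every $x_0$, we have $\rho(x_0)>0$ and $\det H(x_0)\ne0$, and the fibre $H^{-1}(H(x_0))$ avoids $\mathcal Z$. This fibre is discrete and compact, hence finite.

Call a point $x'$ in the fibre a *twin* of $x_0$ if $T_{x'}=\pm T_{x_0}$. Twin pairs outside $\mathcal Z$ lie on countably many analytic graphs $x'=h(x)$ defined by $\pi H(x')=\pi H(x)$. Suppose that $H\circ h=H$ and $T_{h(x)}=sT_x$, with $s=\pm1$, on a set of positive measure. Then both identities hold throughout the connected domain of $h$. Differentiating the first gives $dh=sI$, so $h(x)=sx+c$. The function $\rho(sx+c)-\rho(x)$ is affine and decays, so it vanishes. Thus $h$ is the identity or a point symmetry of $\rho$.

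Consequently, almost every $x_0$ has no twin other than itself and, in case (S), $-x_0$. Fix such a point and write $T=T_{x_0}$.

*Step 2: the shape.* Regard $T$ as the surjective linear map from symmetric matrices to $\mathbb R^2$ with $T(Y\odot Z)=T(Y,Z,\cdot)$. Define the cubic polynomial $P_T(W)=T(W)\cdot W\,T(W)$, so that

$$P_T(Y\odot Z)=T(Y,Y,Z)\,T(Y,Z,Z).$$

Taking $Y=Z$ shows that $P_T\equiv sP_{T'}$, with $s=\pm1$, forces $s=1$ and $T'=\pm T$.

On the line $T(W)=-k$ we have $P_T(W)=k\cdot Wk$. For almost every $k$, this affine function is nonconstant and $T(k^\perp,k^\perp,k^\perp)\neq0$. Its zero $W_*$ is then indefinite. Otherwise $W_*=c\,k^\perp\odot k^\perp$ with $c\neq0$, which contradicts $T(W_*)\cdot k^\perp=0$. So an interval of the line consists of indefinite matrices with $P_T>0$.

For almost every $k$, we can choose $W_0$ in this interval outside the zero sets of all the nonzero polynomials $P_T\pm P_{T_{x'}}$, with $x'$ in the fibre. Factor $W_0=Y_0\odot Z_0$ and rescale the factors so that

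$$T(Y_0,Y_0,Z_0)=T(Y_0,Z_0,Z_0)=\nu\ne0 .$$

*Step 3: existence.* Put $y=\ell Y$ and $z=\ell Z$. A symmetric $B$ solving (5) exists exactly when $y\cdot\nabla_yD=z\cdot\nabla_zD$. The map

$$\big(\ell^{-2}\nabla_xD,\ \ 2\ell^{-3}(y\cdot\nabla_yD-z\cdot\nabla_zD)\big)$$

extends smoothly to $\ell=0$. Its value there, at $x_0$, is $\big(T(Y\odot Z),\,T(Y,Y,Z)-T(Y,Z,Z)\big)$. This is a submersion at $(Y_0,Z_0)$: the first component is a submersion, and the variation $(Y_0,-Z_0)$ changes only the second, by $2\nu$. The implicit function theorem gives smooth families of quartets near $(x_0,\ell^2k)$. Let $q_\ell$ be the member with base $x_0$ and wave vector $\ell^2k$. It satisfies condition 1 for small $\ell$.

*Step 4: condition 2.* Put also $x=x_0+\ell X$ and $B=H(x_0)+\ell\Gamma$. After rescaling its components, $\Psi$ converges smoothly to

$$\big(T(Z,X+Y+\tfrac12Z,\cdot)-\Gamma Z,\ \ T(Y,X+Z+\tfrac12Y,\cdot)-\Gamma Y,\ \ Y\odot Z,\ \ \Gamma\big). \tag{6}$$

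A vector in the kernel of the differential has $\dot\Gamma=0$ and $(\dot Y,\dot Z)=c(Y_0,-Z_0)$. Pair the first component of (6) with $Y$ and the second with $Z$, and subtract. Differentiating the result gives $c\nu=0$. Then $T(\dot X,\cdot,\cdot)=0$, so $\dot X=0$. For small $\ell$, the rescaled $\Psi$ is therefore an injective immersion on a neighbourhood of fixed size.

*Step 5: condition 3.* For any quartet, set $E=D-B\cdot W$. As a function of $y$, this expression vanishes at $0$, is critical at the quartet, and has Hessian $O(|z|)$. The same holds with $y,z$ exchanged. Hence

$$|E|\le C|y||z|\min(|y|,|z|). \tag{7}$$

If $y,z=O(\ell)$, Taylor's formula also gives

$$E=-\tfrac12T_x(y,y,z)+O(\ell^4)=-\tfrac12T_x(y,z,z)+O(\ell^4). \tag{8}$$

Let $(W,B,D)$ be the label of $q_\ell$. Suppose that, along a sequence $\ell\to0$, quartets $q'$ have labels $(sW,B,sD)$ with $s=\pm1$. Up to exchange, $y'=\lambda y$ and $z'=sz/\lambda$. Since $|E'|=|E|\sim|\nu|\ell^3/2$, inequality (7) bounds $|\lambda|$ above and below. Equations (5) then give $H(x')=H(x_0)+O(\ell)$.

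Along a subsequence, $\lambda\to\lambda_*$ and $x'$ tends to a point $x_*$ of the fibre. Multiplying the two relations (8) for $q'$ gives $sP_{T_{x_*}}(W_0)=\nu^2=P_T(W_0)$. By the choice of $W_0$, we have $s=1$ and $x_*$ is a twin. After reflecting $q'$ if necessary, $x_*=x_0$. Since $H$ is an immersion there, $x'=x_0+O(\ell)$.

Now (8) gives $\lambda_*=1$, and (6) gives $(x'-x_0)/\ell\to0$. Step 4 implies $q'=q_\ell$. Thus $q_\ell$ is regular for small $\ell$.

Finally, fix such an $\ell$. Property (C) and the local injectivity of $\Psi$ show that nearby members of the family are also regular. ∎

### B. Writing weak ripples

Let $\sigma\to\infty$. For a family of functions, $u=O(\lambda)$ now means

$$\sup_x\,(1+|x|)^n\,|(\sigma^{-1}\partial)^\beta u|\le C_{n,\beta}\,\lambda\qquad\text{for all }n,\beta .$$

We write $O_{\mathcal S}(\lambda)$ if these bounds hold with $\partial$ in place of $\sigma^{-1}\partial$.

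**Lemma 3.** *Take finitely many real smooth $\vartheta_j$ and complex $\alpha_j\in C_c^\infty(\mathbb R^2\setminus0)$ with $(x,\nabla\vartheta_j(x))\in\mathcal O$ on $\operatorname{supp}\alpha_j$. In case* (S)*, assume that they are even. There are $r=O_{\mathcal S}(\sigma^5)$ and a real function*

$$w_0=\operatorname{Re}\sum_j\alpha_je^{i\sigma\vartheta_j}+O(\sigma^{-1})$$

*such that, for $0<\eta\le\sigma^{-d}$, a function of the form*

$$u_0=e^{2i\sigma\rho}\big(\psi+\eta r+i\eta w_0\psi+O(\eta/\sigma)\big) \tag{9}$$

*lies within $L^2$ distance $C\eta^2\sigma^d$ of $\mathcal R$. The exponent $d\ge7$ is absolute.*

*Proof.* For invertible symmetric $B$, put

$$X_B(u)(x)=\iint e^{iy\cdot Bz}\,u(x+y)u(x+z)\bar u(x+y+z)\,dy\,dz .$$

Fourier transformation gives an identity of the kind used in dispersion management [15]:

$$X_B(u)=\frac{4\pi^2}{|\det B|}F_A^{-1}\big(|F_Au|^2F_Au\big),\qquad A=-B^{-1}.$$

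The right side defines $X_B$ on the Sobolev algebra $H^2$. The forward flow of $iX_B$ is $F_A^{-1}N_sF_A$ with $s\ge0$. By the Lie product formula in $H^2$, the solution of

$$\dot u=i|u|^2u+i\eta\int m(t,B)X_B(u)\,dB,\qquad u(0)=\psi, \tag{10}$$

stays in $\mathcal R$ if $m\ge0$ is continuous and supported in a compact set of invertible $B$. We use a bounded $m$, with $0\le t\le2\sigma$ and with $B/\sigma$ in a fixed compact set of invertible matrices.

Write $u=N_tv$. The vector field for $v$ is $\eta$ times a field whose norm and Lipschitz constant on the unit $H^2$ ball about $\psi$ grow at most like an absolute power of $\sigma$. The same is true of the first two derivatives of $N_{2\sigma}$. Moreover,

$$dN_s(u)h=e^{is|u|^2}\big(h+2is\operatorname{Re}(\bar uh)u\big).$$

So, for a sufficiently large absolute $d$, the solution exists up to $t=2\sigma$. Up to an $H^2$ error $C\eta^2\sigma^d$,

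$$u(2\sigma)=e^{2i\sigma\rho}\Big(\psi+\eta\int_0^{2\sigma}\big[h_t+2i(2\sigma-t)\operatorname{Re}(\bar\psi h_t)\psi\big]dt\Big), \tag{11}$$

where

$$h_t=i\int m(t,B)\,e^{i(B\cdot W-tD)}\,\psi(x+y)\psi(x+z)\bar\psi(x+y+z)\,dy\,dz\,dB .$$

The first-order term is linear in $m$. By a partition of unity, it suffices to treat one $\vartheta$ on a small patch carrying regular quartets $q_\xi$ with base $\xi$, wave vector $\nabla\vartheta(\xi)$ and label $(W_\xi,B_\xi,D_\xi)$. In case (S), take the patch disjoint from its reflection. The result on the reflected patch then follows by parity.

For $b$ smooth and compactly supported in the patch, set

$$\mu(t,B)=\int b(\xi)\exp\Big(i[\sigma\vartheta(\xi)-B\cdot W_\xi+tD_\xi]-\frac{|B-\sigma B_\xi|^2+(t-\sigma)^2}{4\sigma}\Big)d\xi,$$

$$m=\chi(B/\sigma)\,\big(\|b\|_{L^1}+\operatorname{Re}\mu\big)\ \ge0 .$$

Here $\chi\geq0$ is a smooth cutoff, compactly supported among invertible matrices and equal to one near all the $B_\xi$.

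Integrating the constant term of $m$ over $B$ gives $\sigma^3$ times a Schwartz function of $\sigma W$. Since $|\partial_x^\beta D|\le C_\beta|y||z|\le 2C_\beta|W|$, this factor absorbs all $x$-derivatives of $e^{-itD}$. This term contributes $O_{\mathcal S}(\sigma^3)$ to $h_t$, and hence $r=O_{\mathcal S}(\sigma^5)$ to (11).

In the term $\operatorname{Re}\mu$, removing the cutoffs in $B$ and $t$ costs an exponentially small error. Gaussian integration gives

$$\int\mu\,e^{\pm i(B\cdot W-tD)}\,dt\,dB=(4\pi\sigma)^2\int b(\xi)e^{i\sigma\varphi_\pm}d\xi,$$

$$\varphi_\pm=\vartheta(\xi)+B_\xi\cdot(\pm W-W_\xi)-(\pm D-D_\xi)+i|{\pm W}-W_\xi|^2+i(\pm D-D_\xi)^2 .$$

Including the weight $2\sigma-t$ multiplies the integrand on the right by $\sigma[1+2i(\pm D-D_\xi)]$. We are left with six-dimensional oscillatory integrals in $(\xi,y,z)$.

A critical point with $\operatorname{Im}\varphi_\pm=0$ is a quartet with label $(\pm W_\xi,B_\xi,\pm D_\xi)$. By condition 3, $\varphi_-$ has none. For $x$ in the patch, the only candidates for $\varphi_+$ have $\xi=x$ and $(y,z)=(y_x,z_x)$, up to exchange. They are critical, because $\nabla_\xi\varphi_+=\nabla\vartheta+\nabla_xD=0$ there. At these points $\varphi_+=\vartheta(x)$ and $\nabla_x\varphi_+=\nabla\vartheta(x)$.

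These critical points are nondegenerate. The imaginary part of the Hessian is positive semidefinite, so the kernel is spanned by real vectors $(\dot\xi,\dot y,\dot z)$ annihilated by both its real and imaginary parts. The imaginary part gives $\dot W=dW_\xi\,\dot\xi$. The real part says that $(0,\dot y,\dot z,dB_\xi\,\dot\xi)$ solves the linearization of (5). This vector therefore has the same image under $d\Psi$ as $dq_\xi\,\dot\xi$. By condition 2 the two vectors coincide, so $\dot\xi=\dot y=\dot z=0$.

We now apply [16, Theorems 7.7.1 and 7.7.5] to phases with $\operatorname{Im}\varphi\ge0$. A compact region where $|d\varphi|^2+\operatorname{Im}\varphi>0$ contributes less than any power of $\sigma^{-1}$. A nondegenerate critical point with real critical value contributes $e^{i\sigma\varphi}\det(\sigma\varphi''/2\pi i)^{-1/2}$ times the amplitude, with an error one order smaller in $\sigma$.

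The noncompact region is negligible too. Property (C) bounds $|d\varphi|^2+\operatorname{Im}\varphi$ below there, derivatives of $\varphi$ grow polynomially, and the amplitudes are Schwartz in $(x,y,z)$. These arguments also apply after any number of derivatives $\sigma^{-1}\partial_x$.

Thus $\operatorname{Re}\mu$ contributes $O(\sigma^{-1})$ to $\int h_t\,dt$. Its contribution to $2\int(2\sigma-t)\operatorname{Re}(\bar\psi h_t)\,dt$ is

$$\operatorname{Re}\big(c(x)b(x)e^{i\sigma\vartheta(x)}\big)+O(\sigma^{-1}),$$

together with its reflection in case (S). The two critical points contribute equally, so condition 1 makes the smooth function $c$ nowhere zero on the patch. Choosing $b=\alpha/c$ proves the lemma. ∎

### C. Amplifying the ripples

Fix an integer $J>2d$ and put

$$\delta=\sigma^{-1/4},\qquad F=e^{i\delta\sigma^{-2}\Delta/2},\qquad \eta_j=(\sigma\delta)^{j-J}\quad(0\le j\le J).$$

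Take $u_0$ from (9) with $\eta=\eta_0$, and let $v_0=e^{2i\sigma\rho}(\psi+\eta_0r)$. Apply the same pulses to both:

$$u_{j+1}=N_\sigma Fu_j,\qquad v_{j+1}=N_\sigma Fv_j .$$

The flight $F$ preserves the bounds $O(\lambda)$ and can be Taylor expanded in $\delta$ within them. Indeed, in the variable $\sigma x$, the operator $(1-\Delta)^{-n}e^{i\delta\Delta/2}$ has a kernel with any prescribed number of uniformly bounded absolute moments when $n$ is large.

The reference states satisfy

$$v_j=e^{i(j+2)\sigma\rho}a_j,\qquad a_j=\psi+O_{\mathcal S}(\delta),\qquad |a_j|^2=\rho+O_{\mathcal S}(\delta/\sigma). \tag{12}$$

To see this, note that during a flight, for $0\le s\le1$,

$$\partial_sa=\frac{i\delta}{2\sigma^2}\big(\nabla+i(j+2)\sigma\nabla\rho\big)^2a .$$

Weighted energy estimates bound $a$ uniformly in the Schwartz class. The right side is then $-\frac i2\delta(j+2)^2|\nabla\rho|^2a+O_{\mathcal S}(\delta/\sigma)$, which preserves both estimates in (12). The next pulse multiplies the amplitude by $e^{i\sigma(|a|^2-\rho)}=1+O_{\mathcal S}(\delta)$.

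We claim that there are real $w_j=O(1)$ with

$$u_j=v_je^{i\eta_jw_j}+O(\eta_j/\sigma),\qquad w_{j+1}=-\rho\,\sigma^{-2}\Delta w_j+O(\delta). \tag{13}$$

The first formula holds at $j=0$ by (9). Assume it at step $j$. Since $u_j-v_j=O(\eta_j)$,

$$Fu_j=(Fv_j)e^{i\eta_jw_j}+O(\delta\eta_j).$$

The continuity equation and Taylor's formula give

$$\begin{aligned}|Fu_j|^2-|Fv_j|^2&=|u_j|^2-|v_j|^2-\delta\sigma^{-2}\operatorname{div}\operatorname{Im}(\bar u_j\nabla u_j-\bar v_j\nabla v_j)+O(\delta^2\eta_j)\\&=-\delta\eta_j\,\rho\,\sigma^{-2}\Delta w_j+O(\delta^2\eta_j).\end{aligned}$$

The pulse $N_\sigma$ turns $\sigma$ times this difference into a relative phase. Define

$$\eta_{j+1}w_{j+1}=\eta_jw_j+\sigma\big(|Fu_j|^2-|Fv_j|^2\big).$$

Since $\delta\eta_j=\eta_{j+1}/\sigma$, this proves (13).

We must also propagate the error in Lemma 3. Considering separately $|u-v|\ge|v|$ and $|u-v|<|v|$ gives

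$$|N_\sigma u-N_\sigma v|\le3(1+\sigma|v|^2)\,|u-v| .$$

The functions $Fu_j$ are uniformly bounded, so

$$\operatorname{dist}_{L^2}(u_J,\mathcal R)\le C\sigma^{J}\eta_0^2\sigma^d=C\sigma^{d-J/2}\to0 .$$

Finally, $\eta_J=1$, and (13) multiplies each amplitude $\alpha_j$ by $(\rho|\nabla\vartheta_j|^2)^J$. This factor is nonzero on $\operatorname{supp}\alpha_j$, so we can divide by it in advance. For all $\alpha_j,\vartheta_j$ allowed in Lemma 3, we conclude that

$$\operatorname{dist}_{L^2}\Big(\psi\,\exp i\big[(J+2)\sigma\rho+\operatorname{Re}\textstyle\sum_j\alpha_je^{i\sigma\vartheta_j}\big],\ \mathcal R\Big)\to0. \tag{14}$$

### D. Cancelling the large phase

Let $\Theta=(J+2)\rho+\frac12x\cdot Qx$. For $x\neq0$, the map $Q\mapsto Qx$ is onto. By Lemma 2 and Fubini's theorem, we can choose $Q$ so that, for almost every $x$, the pair $(x,\kappa\nabla\Theta(x))$ lies in $\mathcal O$ for all small $\kappa>0$. The open sets

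$$\Omega_n=\{x\ne0:\ (x,jn^{-2}\nabla\Theta(x))\in\mathcal O\ \text{ for }1\le j\le n\}$$

therefore satisfy $\int_{\mathbb R^2\setminus\Omega_n}\rho\to0$.

Define

$$p_n(\theta)=\int_0^\theta\big(1-c_n\sin^{2n}(s/2)\big)ds,\qquad c_n=4^n\Big/\binom{2n}{n}\le2n+1 .$$

This is an odd trigonometric polynomial of degree $n$. For fixed $0<\gamma<\pi$ and $|\theta|\le\pi-\gamma$,

$$n^2|p_n(\theta)-\theta|\le\pi n^2c_n\cos^{2n}(\gamma/2)\to0. \tag{15}$$

Choose a real $\zeta\in C_c^\infty(\Omega_n)$ equal to one outside a set of small $\rho$-mass. Take it even in case (S). Put $\theta=(\sigma\Theta-f)/n^2$. The function $-n^2\zeta p_n(\theta)$ is an admissible sum in (14), with $\vartheta_j=j\Theta/n^2$. Applying the lens $L_{\sigma Q}$ shows that

$$\psi\,e^{if}\exp\big(in^2[\theta-\zeta p_n(\theta)]\big)$$

approaches $\mathcal R$ as $\sigma\to\infty$.

Since $n^2$ is an integer, (15) makes the last factor close to one wherever $\zeta=1$ and $\theta$ is at least $\gamma$ away from $\pi+2\pi\mathbb Z$. Also, $\nabla\Theta\ne0$ on $\operatorname{supp}\zeta$, so $\theta$ becomes equidistributed modulo $2\pi$ there. The excluded strips have limiting mass at most $(\gamma/\pi)\int\rho$.

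Choose $\gamma$ small, then $n$ large, then $\zeta$, and finally $\sigma$ large. Since $\mathcal R$ is closed, $e^{if}\psi\in\mathcal R$. This proves the Proposition. ∎

## IV. SPLIT AND RECOMBINATION

**Proof of the Theorem.** Let $\mathcal A$ consist of the Schwartz functions $\phi$ with $e^{a|k|}\hat\phi\in L^2$ for some $a>0$. These functions are real analytic. The class is preserved by flights and by multiplication by $e^{if}$ for real trigonometric polynomials $f$. After applying an element of $\mathcal G$, we may assume that $\psi_0\in\mathcal A$.

We use the fact that a finite-rank operator $P$ is determined by its Weyl transform $\operatorname{tr}(Pe^{i(k\cdot x+l\cdot p)})$ [12]. Now $F_A^{-1}e^{ik\cdot x}F_A=e^{i(k\cdot x+Ak\cdot p)}$, and the pairs $(k,Ak)$ are dense in $\mathbb R^4$. Hence $P$ is determined by the position densities of all the operators $F_APF_A^{-1}$.

Suppose first that $\psi_0$ is neither even nor odd. Then some density $|F_A\psi_0|^2$ is not even. Its mean position is zero, so it has no centre of symmetry. Let $\mathcal R'$ be the closure of the set of those $\phi\in\mathcal R\cap\mathcal A$ whose density has no centre of symmetry. This set is nonempty. By the Proposition and approximation, it is invariant under all measurable real phases.

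It is also invariant under flights. Take such a $\phi$ and an invertible $A$, and let $e=A^{-1}(1,0)$. The third central moment of $e\cdot x$ in the state $F_Ae^{isf}\phi$ is a cubic polynomial in $s$. Its leading coefficient is the third central moment of $\partial_1f$ for the normalized density $|\phi|^2$. Choose $\partial_1f=\cos\kappa x_1+\cos2\kappa x_1$. This coefficient tends to $3/4$ as $\kappa\to\infty$, so we can fix $\kappa$ for which it is nonzero. For small $s\ne0$, the density of $F_Ae^{isf}\phi$ then has no centre of symmetry. Letting $s\to0$ gives $F_A\phi\in\mathcal R'$. Singular $A$ follow by continuity.

If $\psi_0$ is even or odd, let $\mathcal R'$ be the closure of $\mathcal R\cap\mathcal A$, and work in the corresponding subspace of $L^2$. This set is invariant under flights and all even real phases.

We finish with a nearest-point argument in the spirit of Bony [17]. In a Hilbert space, the points having a nearest point in a given nonempty closed set are dense [18]. Let $u\ne0$ have nearest point $\phi\in\mathcal R'$. Since $\mathcal R'$ lies on a sphere, $\phi$ maximizes $\operatorname{Re}\langle u,\cdot\rangle$ on it. Invariance under $F_A^{-1}e^{if}F_A$ forces

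$$\overline{F_Au}\;F_A\phi\ge0\quad\text{almost everywhere, for every }A .$$

In the parity case this product is even, so even $f$ suffice. All the position densities of $|\phi\rangle\langle u|-|u\rangle\langle\phi|$ therefore vanish, and $u$ is a real multiple of $\phi$. Thus $\mathcal R'$ is dense in $\mathbb S(\psi_0)$, and $\mathcal R=\mathbb S(\psi_0)$. Lemma 1 completes the proof. ∎

Because the Theorem allows any localized initial state, it can be applied again to the state it has produced.

**Corollary.** *Let $\psi_0$ be as in the Theorem, and take any $\phi_n\in\mathbb S(\psi_0)$ and $\epsilon_n>0$. There is a smooth $K$ on $[0,\infty)$ for which the solution never collapses and*

$$\min_\beta\|\psi(n)-e^{i\beta}\phi_n\|_{L^2}<\epsilon_n\qquad(n=1,2,\dots).$$

*Proof.* We check that the hypotheses persist. The means remain zero by Ehrenfest's equations. Parity is conserved in both time directions, so $\mathbb S(\psi(t))=\mathbb S(\psi_0)$.

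Let $U\psi_0$ decay exponentially, and put $V_\xi=U^{-1}e^{i\xi\cdot x}U$. By interpolation, the derivatives of $U\psi_0$ also decay exponentially. Hence $\xi\mapsto V_\xi\psi_0$ is real analytic in $\Sigma$. The flow $\Phi$ of (2) is real analytic and commutes with phase-space translations. So $V_\xi\Phi(\psi_0)=\Phi(V_\xi\psi_0)$ is real analytic near $\xi=0$. This implies that $U\Phi(\psi_0)$ decays exponentially, so $\psi(t)$ is localized.

Apply the Theorem on successive unit intervals. The controls join smoothly. ∎

For example, let $g>0$ and start from a Gaussian with twice the Townes atom number. Take the odd-numbered targets to be a normalized symmetric pair of Townes solitons, with any separation and opposite velocities. Take the even-numbered targets to be the Gaussian. The condensate then splits and returns to a single cloud forever, with errors that tend to zero as fast as we prescribe.

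An arbitrarily small violation of parity in the initial state allows any number of fragments, with unequal populations and chosen relative phases. A sequence of targets dense in $\mathbb S(\psi_0)$ gives a trajectory that is dense up to a constant phase.

Both anisotropy and interaction are needed. For $r_1=r_2$, equations (3) and (4) reduce to evolution in the static trap, so a stationary state is only rescaled and chirped [14]. For $g=0$, a Gaussian remains Gaussian.

## V. CONCLUSION

At any fixed nonzero interaction strength, norm and parity are the only constraints on preparing 2D states from a centred localized condensate by trap modulation. Split-recombination, found in [4] for a special family of infinite norm, is therefore possible for every such condensate. It works at any atom number and can be repeated indefinitely.

The result concerns the model (1), and the approximation is in $L^2$. The modulations depend on the initial state and may be very strong and fast. We have not shown that they are robust to noise or that they stay within the quasi-2D regime of a given experiment. Efficient protocols with bounded trap strength remain to be found.
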